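\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ol}{\overline}
\newcommand{\cH}{\mathcal{H}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{outline}{Outline}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\def\madm{m_{\mathrm{ADM}}}
\def\miso{m_{\mathrm{iso}}}

\begin{document}

\title[Lower semicontinuity of mass in all dimensions]{Lower semicontinuity of mass in all dimensions and a Hawking mass bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider asymptotically flat $n$-manifolds with nonnegative scalar curvature, empty or minimal boundary, and no compact minimal hypersurfaces in the interior. For every $n\ge3$, we prove that total mass is lower semicontinuous on this class under pointed $C^0$ Cheeger--Gromov convergence and under pointed intrinsic flat volume convergence. Jauregui and Lee proved this for $n=3$, in the second case under a uniform isoperimetric hypothesis, which we remove. We also show that semicontinuity fails in every dimension for intrinsic flat convergence without convergence of volume. The main new ingredient is a sharp bound of Hawking type for outward-minimizing, possibly disconnected hypersurfaces, which we deduce from the Riemannian Penrose and mass-capacity inequalities by a fixed point argument.
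\end{abstract}

\maketitle

\section{Introduction}

Call a smooth asymptotically flat manifold \emph{admissible} if its scalar curvature is nonnegative, its boundary is empty or minimal, and its interior contains no compact minimal hypersurface.\footnote{For $n\ge8$, a minimal hypersurface is a stationary hypersurface that may have a closed singular set of dimension at most $n-8$. The proof of Theorem \ref{thm:main} only needs to exclude those that locally minimize area.} In \cite{JL}, J. Jauregui and D. Lee proved the following, where $\miso$ denotes G. Huisken's isoperimetric mass.

\begin{thm}[Lower semicontinuity in dimension three \cite{JL}]\label{thm:JL}
If pointed admissible 3-manifolds $(M_i,g_i,p_i)$ converge in the pointed $C^0$ Cheeger--Gromov sense to a $C^0$ asymptotically flat manifold $N$, then $\miso(N)\le\liminf_{i}\madm(M_i,g_i)$.
\end{thm}

They later extended this to pointed intrinsic flat volume convergence \cite{JL2}, for 3-manifolds without boundary whose isoperimetric constants are uniformly bounded below. In higher dimensions, the best result we know of is due to Jauregui \cite{J2}. It requires $n\le7$, convergence in $C^2$, and an asymptotically Schwarzschild limit. He conjectured that the first and third restrictions are unnecessary, and explained why the proof of Theorem \ref{thm:JL} is confined to dimension three. Earlier, in \cite{J1}, he had conjectured that semicontinuity holds in all dimensions for pointed intrinsic flat convergence.

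Our main result removes all of the restrictions just listed.

\begin{thm}[Lower semicontinuity in all dimensions]\label{thm:main}
Let $(M_i,g_i,p_i)$ be pointed admissible $n$-manifolds, $n\ge3$. Suppose that either
\begin{enumerate}[(a)]
\item they converge in the pointed $C^0$ Cheeger--Gromov sense to a $C^0$ asymptotically flat manifold $N$, or
\item they are oriented and converge in the pointed intrinsic flat volume sense to an asymptotically flat local integral current space $N$.
\end{enumerate}
Then
\[\miso(N)\le\liminf_{i\to\infty}\madm(M_i,g_i).\]
\end{thm}

If $N$ is smooth and asymptotically flat, then large coordinate balls show that $\madm(N)\le\miso(N)$; see \cite{FST} and \cite[Corollary 2.5]{Yu}. Thus the ADM mass itself is lower semicontinuous, and both conjectures of \cite{J2} hold. Recently H. Yu \cite{Yu} proved that $\miso=\madm$ when $n\ge4$ and the mass is positive. His argument uses $C^2$ asymptotics of a fixed metric, which are not controlled along our sequences.

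The volume hypothesis in (b) cannot be dropped, so the conjecture of \cite{J1} is true with convergence of volume and false without it.

\begin{thm}[Failure without convergence of volume]\label{thm:example}
For every $n\ge3$ there are admissible metrics $g_i$ on $\R^n$ with $\madm(g_i)\to0$ such that $(\R^n,g_i,0)$ converges in the pointed intrinsic flat sense to a smooth asymptotically flat manifold of positive mass.
\end{thm}

Theorem \ref{thm:main} rests on two sharp inequalities: a bound of Hawking type (Theorem \ref{thm:hawking}) and an isoperimetric comparison with Schwarzschild space (Theorem \ref{thm:comparison}). The deep results that we quote are the positive mass theorem and Theorem \ref{thm:RPI}. For $n\le7$ these are classical. For $n\ge8$ we rely on the recent preprints of Brendle--Wang \cite{BW} and Bi--Zhu \cite{BZ}.

\begin{outline}
Sections \ref{sec:def} and \ref{sec:iso} collect definitions and known results. Section \ref{sec:outline} explains the strategy and states the two inequalities. Sections \ref{sec:smooth} and \ref{sec:factor} contain a smoothing lemma and the fixed point construction. The last four sections prove Theorems \ref{thm:hawking}, \ref{thm:comparison}, \ref{thm:main} and \ref{thm:example}, in that order.
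\end{outline}

\section{Definitions and notation}\label{sec:def}

Throughout, $n\ge3$ and $\omega$ is the area of the unit sphere in $\R^n$. Manifolds are connected and have compact, possibly empty, boundary.

\begin{definition}
A manifold with a continuous metric $g$ is \emph{$C^0$ asymptotically flat} if the complement of a compact set is an \emph{end} $\{|x|>R_0\}\subset\R^n$ on which $g_{ij}-\delta_{ij}=O(|x|^{-\tau})$ for some $\tau>0$. It is \emph{smooth asymptotically flat} if $g$ is smooth, $g_{ij}-\delta_{ij}=O_2(|x|^{-\tau})$ with $\tau>\frac{n-2}2$, and the scalar curvature is integrable.
\end{definition}

We extend $(M,g)$ to a Riemannian manifold without boundary $\hat M=M\cup W$, where the \emph{fill-in} $W$ is open and precompact. (One may use a second copy of $M$, compactified at infinity. If $\partial M=\emptyset$, then $W=\emptyset$.) A Euclidean-type isoperimetric inequality holds on $\hat M$. A \emph{region} is a bounded set $E\subset\hat M$ of finite perimeter that contains $W$. We write $P(E)$ for its perimeter in $\hat M$ and $|E|$ for the volume of $E\cap M$. For hypersurfaces, $|\cdot|$ denotes area. A region $E$ is \emph{outward-minimizing} if $P(E)\le P(F)$ for all regions $F\supset E$. The mean curvature $H$ of $\partial E$ refers to the outward normal, and that of $\partial M=\partial W$ to the normal pointing into $M$.

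Let $M$ be smooth asymptotically flat. Large coordinate spheres are mean-convex, so intersecting a region with a large coordinate ball does not increase its perimeter. We also use two standard regularity facts (see \cite{Maggi}). Suppose that $P(E)\le P(F)+C|E\triangle F|$ for all regions $F$ with $|E\triangle F|$ small.
\begin{enumerate}
\item[(R1)] If the weak mean curvature of $\partial E\smallsetminus\partial M$ is the restriction of a smooth function on $M$, then $\partial E\smallsetminus\partial M$ is smooth off a closed set of dimension at most $n-8$. It is smooth wherever it is touched by a ball from one side, since the tangent cone there is a half-space.
\item[(R2)] If $\partial M$ is minimal and $E$ locally minimizes perimeter among regions near $\partial M$, then $\partial E$ and $\partial M$ coincide near any common point. Indeed, $\partial E$ is there a $C^{1,\gamma}$ graph with weakly nonnegative mean curvature, and the strong maximum principle applies.
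\end{enumerate}
We call an open region $E$ \emph{almost smooth} if it is a smooth domain near every point of $\ol E$ that is nearest to some point outside $\ol E$. Bounds on its mean curvature refer to the smooth points of $\partial E$.

\begin{lemma}\label{lem:nohorizon}
Let $M$ be admissible. If a region $E$ satisfies $P(E)\le P(F)$ for all regions $F$ with $|E\triangle F|$ small, then $E=W$.
\end{lemma}
\begin{proof}
By (R1) and (R2), $\partial E\smallsetminus\partial M$ is a compact minimal hypersurface, so it is empty. Since $M$ is connected and $E$ is bounded, $E=W$.
\end{proof}

\begin{definition}
The manifolds $(M_i,g_i,p_i)$ converge to $(N,h,q)$ in the \emph{pointed $C^0$ Cheeger--Gromov sense} if for each $\rho>0$ there are an open set $U\supset B(q,\rho)$ and, for large $i$, smooth embeddings $\Phi_i:U\to M_i$ with $\Phi_i(U)\supset B(p_i,\rho)$ and $\Phi_i^*g_i\to h$ uniformly.
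\end{definition}

For the second kind of convergence we recall from \cite{JL2} only what we use. Outside a compact set, an \emph{asymptotically flat local integral current space} $(N,d,T)$ is an end with a $C^0$ asymptotically flat metric $h$. On the end, $d$ agrees locally with the distance of $h$, the current $T$ is integration, and its mass measure is the volume of $h$.

\begin{definition}
Oriented manifolds $(M_i,g_i,p_i)$ converge to $(N,q)$ in the \emph{pointed intrinsic flat sense} if, for arbitrarily large $\rho$, the balls $B(p_i,\rho)$ and $B(q,\rho)$ embed isometrically in one complete metric space in which their integral currents converge in the flat norm and $p_i\to q$. If the volumes of the balls also converge to the mass of the limit ball, we speak of \emph{pointed intrinsic flat volume convergence}.
\end{definition}

\section{Isoperimetric mass and the Penrose inequality}\label{sec:iso}

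\begin{definition}[Huisken \cite{Hu}]
If $\Omega$ is a region with $P(\Omega)=\omega r^{n-1}$, set
\[\miso(\Omega)=\frac{2}{\omega r^2}\Big(|\Omega|-\frac\omega n r^n\Big).\]
The \emph{isoperimetric mass} $\miso(N)$ is the supremum of $\limsup_j\miso(\Omega_j)$ over all exhaustions of $N$ by regions $\Omega_j$.
\end{definition}

This depends only on the end of $N$, so it is defined in both cases of Theorem \ref{thm:main}.

For $m\ge0$, let $A_m=\omega(2m)^{\frac{n-1}{n-2}}$ be the area of the horizon in the Schwarzschild space of mass $m$. For $A=\omega r^{n-1}\ge A_m$, the volume between the horizon and the symmetric sphere of area $A$ is
\[\phi_m(A)=\int_{(2m)^{1/(n-2)}}^{r}\frac{\omega s^{n-1}\,ds}{\sqrt{1-2ms^{2-n}}}.\]
We put $\phi_m=0$ on $[0,A_m]$. Then $\phi_m(A)$ is continuous in $(m,A)$ and nondecreasing in $A$, and
\begin{equation}\label{eq:phiprime}
\frac1{\phi_m'(A)}=\frac{n-1}{r}\sqrt{1-2mr^{2-n}}\qquad\text{for }A>A_m.
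\end{equation}
The integrand above is $\omega s^{n-1}+\omega ms+O(1)$ for large $s$, and $\phi_m'=O(r)$. So for any constant $C$,
\begin{equation}\label{eq:phiasym}
\phi_m(\omega r^{n-1}+C)+C=\frac\omega nr^n+\frac\omega2mr^2+O(r)\qquad\text{as }r\to\infty.
\end{equation}

By the positive mass theorem, now known in all dimensions \cite{BW}, nonnegative scalar curvature and empty or minimal boundary imply $\madm\ge0$. We also need the following.

\begin{thm}[Bray \cite{Bray}, Bray--Lee \cite{BL}, Bi--Zhu \cite{BZ}]\label{thm:RPI}
Let $(M^n,g)$ be smooth asymptotically flat, with nonnegative scalar curvature and nonempty boundary satisfying $H<0$. Let $A$ be the infimum of the perimeters of regions, and let $\psi$ be the harmonic function that vanishes on $\partial M$ and tends to $1$ at infinity. Then
\[\madm\ge\frac12\Big(\frac A\omega\Big)^{\frac{n-2}{n-1}}\qquad\text{and}\qquad\madm\ge\frac1{(n-2)\omega}\int_M|\nabla\psi|^2.\]
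\end{thm}

The first inequality is the Riemannian Penrose inequality \cite[Theorem 1.2]{BZ} (see also \cite{OA}), applied to the outermost minimizing enclosure of $\partial M$. This enclosure misses $\partial M$ because $H<0$. The second is Bray's mass-capacity inequality for a smooth boundary, which follows from the positive mass theorem by doubling; see \cite{Bray}, \cite{HM} and \cite[Section 3]{BZ}.

\section{Outline of proof and main difficulties}\label{sec:outline}

The proof of Theorem \ref{thm:JL} uses the theorem of Huisken and Ilmanen \cite{HI} that the ADM mass bounds the Hawking mass of a connected outward-minimizing surface. That theorem depends on Gauss--Bonnet. The substitute used in \cite{J2}, due to McCormick and Miao \cite{MM}, involves the intrinsic scalar curvature of the hypersurface, on which $C^0$ convergence gives no control. We prove a bound that involves only area and mean curvature.

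\begin{thm}[Hawking mass bound]\label{thm:hawking}
Let $(M^n,g)$ be smooth asymptotically flat with nonnegative scalar curvature. Let $E$ be an almost smooth outward-minimizing region with $P(E)=\omega r^{n-1}>0$ and $H\le(n-1)\kappa$, where $0\le\kappa r<1$. Then
\[\madm(M,g)\ge\tfrac12r^{n-2}(1-\kappa^2r^2).\]
\end{thm}

Equality holds for the symmetric spheres in Schwarzschild space of positive mass, and $\kappa=0$ is the Penrose inequality. For $n=3$ and constant $H$, the right side is the Hawking mass. The boundary need not be connected.

The natural first attempt is to make the boundary minimal by a harmonic conformal factor $u$ with a Robin condition, in the spirit of \cite{HM}, and then apply Theorem \ref{thm:RPI}. Neither of its inequalities suffices alone. Together they give the sharp bound, \emph{provided} that the boundary is still outward-minimizing in the new metric. In general it is not. We therefore let $u$ solve an equation whose source lies on the hypersurfaces that minimize area in the \emph{new} metric. These depend on $u$ and need not be unique, so we find $u$ as a fixed point of a set-valued map.

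Since Theorem \ref{thm:hawking} allows disconnected and singular boundaries, it applies directly to solutions of an isoperimetric problem. This use of Hawking mass goes back to Bray's thesis \cite{BrayThesis}; see also \cite{BFM}. It gives the following sharp replacement for \cite[Theorem 17]{JL}.

\begin{thm}[Isoperimetric comparison]\label{thm:comparison}
Let $(M^n,g)$ be smooth asymptotically flat, with nonnegative scalar curvature and empty or minimal boundary, and let $m\ge\madm(M,g)$. For every region $\Omega$ there is a region $E$ with
\[P(E)\le A_m\qquad\text{and}\qquad|\Omega\smallsetminus E|\le\phi_m(P(\Omega)).\]
\end{thm}

To prove Theorem \ref{thm:main}, we apply this in the part of $M_i$ that resembles a large annulus in $N$. Having bounded perimeter, $E$ contains either very little of the annulus or nearly all of it. In the second case, minimizing perimeter would produce a compact minimal hypersurface. Hence $E$ removes only a bounded volume, which \eqref{eq:phiasym} shows to be negligible.

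\section{Smoothing a singular boundary}\label{sec:smooth}

The next lemma is a version of Gromov's mean-convex smoothing \cite{Gromov} (see also \cite{KH,BZ}). We include a proof because we need to control area.

\begin{lemma}\label{lem:smooth}
Let $E$ be a nonempty almost smooth region with $H\le\lambda$, where $\lambda\in\R$. For each $\lambda'>\lambda$ and $\epsilon>0$ there is a smooth region $E'\supset\ol E$ with connected complement, $H<\lambda'$, and $P(E')\le P(E)+\epsilon$.
\end{lemma}

\begin{proof}
Fix $\lambda''\in(\lambda,\lambda')$ and a small $t_0>0$. Let $d=\dist(\cdot,E)$ and $K=\{t_0\le d\le4t_0\}$. Every point of $K$ lies on a minimizing normal geodesic from a smooth point of $\partial E$. By the Riccati equation,
\begin{equation}\label{eq:HK}
|\{t\le d\le t'\}|\le(1+Ct_0)(t'-t)P(E)\qquad\text{for }t_0\le t<t'\le4t_0.
\end{equation}

Let $x\in K$ have nearest point $y\in\partial E$. Bend $\partial E$ slightly into $E$ around $y$, to second order, so that it has no focal point up to and including $x$. Its normal exponential map defines a smooth distance function near $x$ that is at least $d$, with equality at $x$. Adding $\dist(\cdot,x)^4$ gives a smooth function $f_x$ on a ball $\ol B_\rho(x)$ such that
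\[f_x(x)=d(x),\qquad f_x\ge d+\dist(\cdot,x)^4,\qquad\tfrac12\le|\nabla f_x|\le1+t_0.\]
If $t_0$, the bending and $\rho$ are small, its level sets have $H<\lambda''$. The pairs $(x,y)$ form a compact set on which $y$ is always a smooth point, so $\rho$ can be chosen independent of $x$.

Fix $\delta>0$ with $2\delta<\min(\rho^4,t_0^2)$. A fine finite net in $K$ gives functions $f_j$ with $d\le\min_jf_j\le d+\delta$ on $K$. Put $\nu_j=\nabla f_j/|\nabla f_j|$. Let $\zeta$ vanish on $(-\infty,0]$ and satisfy $\zeta'(s)=e^{s-1/s}$ for $s>0$, so that $\zeta''\ge\zeta'$. For $k>1/\delta$, define $F$ on $K$ by
\[\sum_j\zeta\big(k(F-f_j)\big)=\zeta(1).\]
Then $\min f_j<F\le\min f_j+1/k<d+2\delta$. Call $j$ \emph{active} where $f_j<F$. No index is active near the boundary of its ball, so $F$ is smooth. Moreover $\nabla F$ is a convex combination of the active $\nabla f_j$.

Consider the values $t$ such that at some point of $K$ we have $f_i=f_j=t\le d+2\delta$ and $\nu_i=-\nu_j$. They form a compact set. It has measure zero, by Sard's theorem for $f_i$ restricted to the hypersurface $\{f_i=f_j,\ \nabla f_i\ne\nabla f_j\}$. Choose a compact set $I\subset[2t_0,3t_0]$ that avoids these values and has measure at least $(1-t_0)t_0$. By compactness there is $c>0$ such that, for all large $k$, active indices satisfy $|\nu_i+\nu_j|\ge c$ wherever $F\in I$. By \eqref{eq:HK}, the co-area formula and Sard's theorem, $F$ has a regular value $t\in I$ with $|\{F=t\}|\le(1+Ct_0)P(E)$.

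It remains to estimate $H$ on this hypersurface, which is a level set of $-\sum_j\zeta(k(t-f_j))$. Let $\pi_j$ be proportional to $\zeta'(k(t-f_j))|\nabla f_j|$, with $\sum\pi_j=1$. The outward normal is $\nu=Z/|Z|$, where $Z=\sum\pi_j\nu_j$. Put $s_j=|\nu\wedge\nu_j|$. Tracing the Hessian over $\nu^\perp$ gives
\[|Z|H\le\sum_j\pi_j\Big(\lambda''+C's_j-\frac k2s_j^2\Big),\]
where $C'$ denotes constants independent of $k$. Since $|\nu_i-\nu_j||\nu_i+\nu_j|=2|\nu_i\wedge\nu_j|\le2(s_i+s_j)$, we also have
\[0\le1-|Z|\le1-|Z|^2=\tfrac12\sum_{i,j}\pi_i\pi_j|\nu_i-\nu_j|^2\le C'\sum_j\pi_js_j^2.\]
Therefore $|Z|(H-\lambda')\le\lambda''-\lambda'+C'/k<0$ for large $k$. Take $E'$ to be $\{d<t_0\}\cup\{F<t\}$, together with the bounded components of its complement.
\end{proof}

\section{A conformal factor adapted to its minimizers}\label{sec:factor}

\begin{assumption}\label{ass}
$(M,g)$ is smooth asymptotically flat with nonnegative scalar curvature and mass $m$. Its boundary $\Sigma$ has area $\omega r^{n-1}>0$ and satisfies $H<(n-1)\kappa$, where $w:=\kappa r\in(0,1)$.
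\end{assumption}

Let $p=\frac{2(n-1)}{n-2}$, and let $A\in(0,|\Sigma|]$ be the infimum of the perimeters of regions. We fix parameters $L\ge4$ and $\epsilon\in(0,1)$. Constants $C$ depend only on $(\hat M,g,W,\kappa)$. Constants $C_L$ and $c_L$ may also depend on $L$, but not on $\epsilon$. Balls are taken in $\hat M$. For a measure $\mu$ on $M$, set
\[\|\mu\|=\sup_{x,\ \rho\le1}\rho^{1-n}\mu(B_\rho(x)).\]

\subsection{Weighted minimizers}
A \emph{weight} is a continuous function $f:M\to[1,L]$. Define
\[P_f(E)=\int_{\partial^*E}f^p\,d\cH^{n-1},\qquad\alpha(f)=\inf_EP_f(E)\in[A,L^p|\Sigma|].\]
Thus $P_f$ is perimeter in the metric $f^{4/(n-2)}g$, and $\alpha$ is continuous in the uniform norm. Choose $\eta\in(0,1)$ so small that
\begin{equation}\label{eq:eta}
\eta<(n-1)\kappa-\max_\Sigma H,\qquad\eta|E|<\tfrac12\epsilon A\ \text{ whenever }P(E)\le2L^p|\Sigma|.
\end{equation}
An \emph{$f$-minimizer} is a region that minimizes $P_f(E)+\eta|E|$. The volume term serves only to make mean curvatures strictly negative later on.

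\begin{lemma}\label{lem:min}
For every weight $f$, the following hold.
\begin{enumerate}[(i)]
\item There is a largest $f$-minimizer. Every $f$-minimizer $E$ lies in a bounded set depending only on $L$ and satisfies $P_f(E)<(1+\epsilon)\alpha(f)$.
\item $\|f^p\cH^{n-1}\llcorner\partial^*E\|\le CL^p$.
\item We may take $E$ open, so that for $x\in\partial E$ and $\rho\le1$ both $B_\rho(x)\cap E$ and $B_\rho(x)\smallsetminus E$ have volume at least $c_L\rho^n$ in $\hat M$. In particular, $\cH^{n-1}(\partial E\smallsetminus\partial^*E)=0$.
\item If weights $f_k$ converge uniformly to $f$, then any $f_k$-minimizers subconverge in $L^1$ to an $f$-minimizer, with Hausdorff convergence of the boundaries.
\end{enumerate}
\end{lemma}

\begin{proof}
The direct method gives a minimizer $E$ among sets of finite volume containing $W$. Comparison with $W$ gives $P(E)\le L^p|\Sigma|$, so $|E|\le C_L$. Let $V(s)=|E\cap\{|x|>s\}|$. Comparison with $E\smallsetminus\{|x|>s\}$ and the isoperimetric inequality give $V^{(n-1)/n}\le-C_LV'$. Hence $V(s)=0$ for $s\ge C_L$, and $E$ is a region. By submodularity of $P_f$, a union of two minimizers is a minimizer, so one of greatest volume is the largest. The bound on $P_f(E)$ follows from \eqref{eq:eta}, by comparison with a region having $P_f<(1+\epsilon/2)\alpha(f)$.

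Comparison with $E\cup B_\rho(x)$ gives (ii). By the usual differential inequality, it also gives the lower bound for the volume of $B_\rho(x)\smallsetminus E$. If $B_{\rho/2}(x)$ meets $W$, the bound for $B_\rho(x)\cap E$ holds because $W$ is smooth. Otherwise it follows by comparison with $E\smallsetminus B_s(x)$ for $s<\rho/2$. Finally, (iv) follows from BV compactness, lower semicontinuity and (iii).
\end{proof}

\subsection{Adapted measures}
We consider measures $\sigma=\theta\,\cH^{n-1}\llcorner\Sigma+\varrho\,dV$, where $\theta\in C^\infty(\Sigma)$ and $\varrho\in C_c^\infty(M)$ are nonnegative. Here and below, functions in $C_c^\infty(M)$ need not vanish on $\Sigma$. The constant $C_1$ is fixed in the next lemma.

\begin{definition}\label{def:adapted}
Let $E$ be an $f$-minimizer. Such a measure $\sigma$ is \emph{adapted} to $(f,E)$ if
\begin{enumerate}[(A)]
\item $\theta=1$ on a neighborhood of $\Sigma\cap\partial E$ in $\Sigma$;
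\item $\dist(\cdot,E)<\epsilon$ on $\spt\sigma$;
\item $A\le\sigma(M)\le|\Sigma|$;
\item $\int f^p\,d\sigma<(1+\epsilon)\alpha(f)$;
\item $\|f^p\sigma\|<C_1L^p$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:adapted}
There is a constant $C_1$, independent of $L$ and $\epsilon$, for which every pair $(f,E)$ has an adapted measure.
\end{lemma}

\begin{proof}
Choose $0\le\theta\le1$ satisfying (A) and close in $L^1(\Sigma)$ to the characteristic function of $\Sigma\cap\partial E$. For small $s$, let $k_s(\cdot,y)\le Cs^{-n}$ be a smooth family of probability densities on $M$ supported in $B_s(y)$, and put
\[\varrho(x)=t\int_{\partial E\smallsetminus\Sigma}k_s(x,y)\,d\cH^{n-1}(y),\qquad t\in[0,1].\]
The total mass of $\sigma$ is at most $|\Sigma|$ for $t=0$ and at least $P(E)\ge A$ for $t=1$. So some $t$ gives (C). Condition (B) holds if $s<\epsilon$. For $t=1$, the integral in (D) can be made arbitrarily close to $P_f(E)$, so (D) follows from Lemma \ref{lem:min}(i). Take $s$ so small that $f^p$ varies by at most a factor of $2$ on the balls $B_s(y)$. Then Lemma \ref{lem:min}(ii) gives
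\[\int_{B_\rho(x)}f^p\varrho\le CL^p(\rho+s)^{n-1}\min(1,\rho^n/s^n)\le CL^p\rho^{n-1}.\]
The boundary part obeys the same bound since $\theta\le1$. This proves (E).
\end{proof}

\subsection{Construction of the conformal factor}
Define
\[D(\varphi,\psi)=\frac1{(n-2)\omega}\int_M\langle\nabla\varphi,\nabla\psi\rangle,\qquad D(\varphi)=D(\varphi,\varphi),\]
and let $\dot H^1$ be the completion of $C_c^\infty(M)$ with respect to $D$. If $\mu\ge0$ has compact support and $\|\mu\|<\infty$, its Neumann potential $G\mu\in\dot H^1$ is defined by $D(G\mu,\varphi)=\int\varphi\,d\mu$. The kernel of $G$ is positive, continuous off the diagonal, and at most $C\dist(x,y)^{2-n}$. Splitting it at distance $\rho$ gives
\begin{equation}\label{eq:green}
0\le G\mu\le C\big(\rho\|\mu\|+\rho^{2-n}\mu(M)\big)\qquad\text{for }0<\rho\le1.
\end{equation}
The same splitting shows that if $\|\mu\|$ is bounded and the supports lie in a fixed compact set, then the potentials are equicontinuous and decay uniformly.

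\begin{prop}\label{prop:factor}
Under Assumption \ref{ass} there is an $L$ with the following property. For each $\epsilon\in(0,1)$ there are a smooth weight $u$ with $u-1\in\dot H^1$, a $u$-minimizer $E$, and a measure $\sigma$ adapted to $(u,E)$, such that
\begin{equation}\label{eq:u}
D(u,\varphi)=\frac\kappa{2\omega}\int u\varphi\,d\sigma\qquad\text{for all }\varphi\in\dot H^1.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a truncated equation.} For now $L$ is arbitrary. By Lemma \ref{lem:min}(i) and (B), all adapted measures are supported in one compact set $K$. Let $\mathcal F$ be the uniformly closed convex hull of the functions $\min(L,1+G\mu)$ with $\spt\mu\subset K$ and $\|\mu\|\le\frac\kappa{2\omega}C_1L^{p+1}$. This is a compact convex set of weights.

By Lemma \ref{lem:min}(iv), the pairs $(f,E)$ with $f\in\mathcal F$ and $E$ an $f$-minimizer form a compact metric space, and a fixed measure is adapted to an open set of such pairs. So we can cover this space by finitely many closed sets $\mathcal Z_j$ and choose measures $\sigma_j$ such that $\sigma_j$ is adapted to every pair in $\mathcal Z_j$. Let $\mathcal S$ be the convex hull of the $\sigma_j$, and put
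\[\mathcal S(f)=\operatorname{conv}\{\sigma_j:(f,E)\in\mathcal Z_j\text{ for some }E\}.\]
The set-valued map
\[(f,\sigma)\longmapsto\Big\{\min\Big(L,1+\frac\kappa{2\omega}G(f\sigma)\Big)\Big\}\times\mathcal S(f)\]
sends the compact convex set $\mathcal F\times\mathcal S$ to itself. Its values are nonempty and convex, and its graph is closed because the $\mathcal Z_j$ are compact. By the Kakutani--Fan--Glicksberg theorem \cite{Gl}, it has a fixed point $(f,\sigma)$.

Let $E$ be the largest $f$-minimizer. Conditions (A) and (B) persist when a minimizer is replaced by a larger one, and (C)--(E) do not involve the minimizer. All five conditions are convex in $\sigma$. Hence $\sigma$ is adapted to $(f,E)$. Put
\[\mu=\frac\kappa{2\omega}f\sigma,\qquad a=\mu(M),\qquad u=1+G\mu,\]
so that $f=\min(L,u)$. We must show that $u<L$ when $L$ is large.

\emph{Step 2: $a\le C$.} The function $z=\min(u-1,2)$ satisfies $D(z)=\int z\,d\mu\le2a$. By the Sobolev inequality, $|\{u>2\}|\le Ca^{n/(n-2)}$. The co-area formula and Cauchy--Schwarz then give $t\in(2,3)$ for which $\{u>t\}$ has perimeter at most $Ca^{p/2}$ in the interior of $M$. Since $f\le3$ on the reduced boundary of the region $W\cup\{u>t\}$, we get $\alpha(f)\le C(1+a^{p/2})$. On the other hand, H\"older's inequality with (C) and (D) gives $a^p\le C\alpha(f)$. Thus $a\le C$.

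\emph{Step 3: removing the truncation.} Write $\mu=\mu_1+\mu_2$, where $\mu_1$ is the restriction of $\mu$ to $\{u\le L/2\}$. The function $z=(G\mu_1-L/2)_+$ vanishes on that set, so $D(z)=\int z\,d\mu_1=0$. Hence $G\mu_1\le L/2$ everywhere. Off that set we have $f\le(2/L)^{p-1}f^p$, so (E) gives $\|\mu_2\|\le CL$. By \eqref{eq:green} and Step 2,
\[u\le1+L/2+C(\rho L+\rho^{2-n}).\]
Choose $\rho$ with $C\rho\le\frac14$, and then $L$ large, both independent of $\epsilon$. Then $u<L$, so $f=u$ and \eqref{eq:u} holds. Elliptic regularity shows that $u$ is smooth up to the boundary.
\end{proof}

\section{Proof of Theorem \ref{thm:hawking}}

We first treat a smooth boundary, which need not be outward-minimizing.

\begin{prop}\label{prop:hawking}
Under Assumption \ref{ass}, we have $m\ge\dfrac{A}{2\omega r}(1-w^2)$.
\end{prop}

\begin{proof}
Take $L,u,E,\sigma$ from Proposition \ref{prop:factor}. Put $\tau=\frac\kappa{2\omega}\sigma$ and $a=\int u\,d\tau$. Equation \eqref{eq:u} says that
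\[-\Delta u=\tfrac{n-2}2\kappa\varrho u\ \text{ in }M,\qquad-\partial_\nu u=\tfrac{n-2}2\kappa\theta u\ \text{ on }\Sigma,\]
where $\nu$ points into $M$. So $\tilde g=u^{4/(n-2)}g$ is smooth asymptotically flat, with nonnegative scalar curvature and mass $m+2a$. In this metric $\Sigma$ has mean curvature
\[\tilde H=u^{-\frac2{n-2}}\big(H-(n-1)\kappa\theta\big),\]
and $E$ minimizes $\tilde P(E)+\int_{E\cap M}\tilde\eta\,d\tilde V$, where $\tilde\eta=\eta u^{-2n/(n-2)}$.

We claim that $\partial E$ misses $\Sigma$. At a point $x\in\Sigma\cap\partial E$, condition (A) and \eqref{eq:eta} would give $\tilde H<-\tilde\eta$. Push $\Sigma$ slightly into $M$ near $x$ to get a smooth region $W'\supset W$ containing $x$. The gradient of the signed $\tilde g$-distance to $\partial W'$ then has divergence less than $-\tilde\eta$ on $W'\smallsetminus W$. The set $W'\smallsetminus E$ has positive volume by Lemma \ref{lem:min}(iii). The divergence theorem on this set shows that $E\cup W'$ is a strictly better competitor than $E$, which proves the claim.

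By (R1), $E$ is almost smooth, with $\tilde g$-mean curvature $-\tilde\eta\le-\eta L^{-2n/(n-2)}$. Lemma \ref{lem:smooth} gives a smooth region $E'\supset\ol E$ with connected complement and $\tilde H<0$. Let $\psi$ vanish on $E'$, be $\tilde g$-harmonic outside $E'$, and tend to $1$ at infinity. Theorem \ref{thm:RPI}, applied to the complement of $E'$, gives
\begin{equation}\label{eq:two}
m+2a\ge\frac12\Big(\frac{\alpha(u)}\omega\Big)^{\frac{n-2}{n-1}},\qquad m+2a\ge\frac1{(n-2)\omega}\int_Mu^2|\nabla\psi|^2.
\end{equation}

We now let $\epsilon\to0$ with $L$ fixed, so that $u$, $a$ and $\tau(M)$ stay bounded. The function $\psi$ takes values in $[0,1]$, satisfies $\Div(u^2\nabla\psi)\ge0$ weakly, and vanishes on $E$. De Giorgi's oscillation lemma and Lemma \ref{lem:min}(iii) give $\psi\le C_L\dist(\cdot,E)^{c_L}$. By (B), the function $\xi=u\psi$ is therefore $o(1)$ uniformly on $\spt\tau$. Put $c=D(\xi)$.

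If $\varphi$ is bounded and $\varphi-1\in\dot H^1$, then testing \eqref{eq:u} with $\varphi^2/u-1$ gives Picone's identity
\[\frac1{(n-2)\omega}\int_Mu^2|\nabla(\varphi/u)|^2=D(\varphi)-\int\varphi^2\,d\tau+a.\]
Taking $\varphi=\xi$ and using the second inequality in \eqref{eq:two}, we obtain
\begin{equation}\label{eq:1}
c\le m+a+o(1).
\end{equation}
Taking $\varphi=1+w-w\xi$ and using that the left side is nonnegative, we obtain
\begin{equation}\label{eq:2}
(1+w)^2\tau(M)\le a+w^2c+o(1).
\end{equation}
Next, \eqref{eq:u} gives $D(u,1-\xi)=a+o(1)$, so by Cauchy--Schwarz,
\begin{equation}\label{eq:3}
a^2\le c\,D(u)+o(1).
\end{equation}
Finally, test \eqref{eq:u} with $u-1$. H\"older's inequality, (C), (D) and the first inequality in \eqref{eq:two} give
\begin{equation}\label{eq:4}
a+D(u)=\int u^2\,d\tau\le\frac\kappa{2\omega}|\Sigma|^{\frac1{n-1}}\big((1+\epsilon)\alpha(u)\big)^{\frac{n-2}{n-1}}\le w(m+2a)+o(1).
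\end{equation}

Pass to a subsequence along which $a$, $c$, $D(u)$ and $\tau(M)$ converge, and keep the same names for the limits. From \eqref{eq:1}, \eqref{eq:3} and \eqref{eq:4},
\[a^2\le(m+a)\big(w(m+2a)-a\big),\quad\text{that is,}\quad a(m+2a)\le w(m+a)(m+2a).\]
Since $\alpha(u)\ge A$, \eqref{eq:two} shows that $m+2a>0$. Hence $a\le w(m+a)$, and so $m+a\le m/(1-w)$. Now (C), \eqref{eq:2} and \eqref{eq:1} give
\[(1+w)^2\frac{wA}{2\omega r}\le a+w^2c\le w(1+w)(m+a)\le\frac{w(1+w)}{1-w}\,m.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hawking}]
Let $\kappa'>\kappa$ with $\kappa'r<1$. Lemma \ref{lem:smooth} gives smooth regions $E'\supset\ol E$ with connected complement, $H<(n-1)\kappa'$ and $P(E')\le P(E)+\epsilon$. Every region containing $E'$ has perimeter at least $P(E)$. Apply Proposition \ref{prop:hawking} to $\hat M\smallsetminus E'$, and let $\epsilon\to0$ and $\kappa'\to\kappa$.
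\end{proof}

\section{Proof of Theorem \ref{thm:comparison}}

Fix a large coordinate ball $B\supset\ol\Omega$ and a number $m'>m$. Let $\beta$ be a smooth function with $0\le\beta\le1$ and compact support in $B\smallsetminus\ol W$. On regions, consider
\[J(E)=\phi_{m'}(P(E))-\int_E\beta.\]
Intersecting with $B$ does not increase $J$, so $J$ has a minimizer $E\subset B$.

Suppose that $P(E)=\omega r^{n-1}>A_{m'}$. Since $\phi_{m'}$ is nondecreasing and has positive derivative at $P(E)$, there is a constant $C$ such that every region $F$ with $P(F)<P(E)$ satisfies
\[P(E)-P(F)\le C\big(\phi_{m'}(P(E))-\phi_{m'}(P(F))\big)\le C\int_{E\smallsetminus F}\beta.\]
Thus $E$ is outward-minimizing, and (R1) and (R2) apply. So $E$ is almost smooth, and by the first variation formula and \eqref{eq:phiprime},
\[H=\frac\beta{\phi_{m'}'(P(E))}\le\frac{n-1}r\sqrt{1-2m'r^{2-n}}.\]
Theorem \ref{thm:hawking} now gives $\madm\ge m'$, a contradiction.

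Therefore $P(E)\le A_{m'}$. The inequality $J(E)\le J(\Omega)$ becomes
\[\int_\Omega\beta-\int_E\beta\le\phi_{m'}(P(\Omega)).\]
Let $m'\searrow m$, and let $\beta$ tend in $L^1$ to the characteristic function of $\Omega\smallsetminus W$. Any subsequential $L^1$ limit of the minimizers has the required properties. \qed

\section{Proof of Theorem \ref{thm:main}}

We may assume that the limit inferior is finite. Let $m$ be any larger number, and pass to a subsequence with $\madm(M_i,g_i)\le m$. By Lemma \ref{lem:nohorizon}, the fill-in $W_i$ has the least perimeter of any region in $M_i$. So Theorem \ref{thm:comparison} gives $|\partial M_i|\le A_m$.

Let $\{|x|>R_0\}$ be the end of $N$, with $R_0$ so large that $h$ is uniformly equivalent to the Euclidean metric there. (This is the only use we make of the decay of $h$.) The annuli $Q=\{2R_0<|x|<R\}$ with $R\ge4R_0$ satisfy a relative isoperimetric inequality
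\begin{equation}\label{eq:rel}
\min\big(|Y|,|Q\smallsetminus Y|\big)\le C_0P(Y;Q)^{\frac n{n-1}}\qquad\text{for }Y\subset Q,
\end{equation}
where $P(Y;Q)$ is the perimeter in $Q$ and $C_0$ is independent of $R$. Put
\[\Lambda=(2\sqrt n)^{n-1},\qquad v=C_0\big(\Lambda(A_m+1)\big)^{\frac n{n-1}}.\]

Let $\Omega$ be a smooth region in $N$ that contains everything inside the sphere $|x|=4R_0$, and let $S=\Omega\cap\{|x|>3R_0\}$. Choose $R$ with $\ol S\subset Q$ and $|Q|>2v$. The convergence enters only through the following lemma, which we prove at the end of the section.

\begin{lemma}\label{lem:transfer}
Let $\epsilon\in(0,1)$. For large $i$ there are a region $\Omega_i$ in $M_i$, a bounded set $U_i\subset M_i$, and a map $E\mapsto Y(E)$ from regions in $M_i$ to subsets of $Q$, such that
\begin{enumerate}[(i)]
\item $P(\Omega_i)\le|\partial S|+|\partial M_i|+\epsilon$;
\item $|Y(E)\triangle Y(E')|\le2|(E\triangle E')\cap U_i|$;
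\item $P(Y(E);Q)\le\Lambda(P(E)+1)$;
\item $|Y(W_i)|>v$;
\item $|S\cap Y(E)|\le(1+\epsilon)|\Omega_i\smallsetminus E|$.
\end{enumerate}
\end{lemma}

By (iii) and \eqref{eq:rel}, a region $E$ with $P(E)\le A_m$ satisfies either $|Y(E)|\le v$ or $|Y(E)|\ge|Q|-v$. We claim that the first alternative never occurs. Otherwise, minimize perimeter among regions with $P(E)\le A_m$ and $|Y(E)|\le v$. A minimizer $E$ exists by (ii), since we may intersect with a large coordinate ball. Suppose $F$ is a region with $P(F)<P(E)$ and $|E\triangle F|$ small. By (ii), $F$ fails the second alternative, so it satisfies the first, contrary to the choice of $E$. Thus no such $F$ exists, and Lemma \ref{lem:nohorizon} gives $E=W_i$. This contradicts (iv) and proves the claim.

Now apply Theorem \ref{thm:comparison} to $\Omega_i$. By the claim, the resulting region $E$ has $|Q\smallsetminus Y(E)|\le v$. So (v) and (i) give
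\[|S|-v\le(1+\epsilon)|\Omega_i\smallsetminus E|\le(1+\epsilon)\phi_m(|\partial S|+A_m+\epsilon).\]
Letting $\epsilon\to0$, we find a constant $C$, independent of $\Omega$, such that
\[|\Omega|\le\phi_m(P(\Omega)+C)+C.\]
By smooth approximation, this holds for all late terms of any exhaustion of $N$. Their perimeters tend to infinity, so \eqref{eq:phiasym} gives $\miso(N)\le m$. Theorem \ref{thm:main} follows.

\begin{proof}[Proof of Lemma \ref{lem:transfer}]
In case (a), choose the embeddings $\Phi_i$ on a neighborhood of $\ol Q$ and take
\[\Omega_i=\Phi_i(S)\cup W_i,\qquad U_i=\Phi_i(Q),\qquad Y(E)=Q\smallsetminus\Phi_i^{-1}(E).\]
All five properties follow from the uniform convergence of the metrics.

In case (b), let $Q'$ be a compact annulus in the end with $\ol Q$ in its interior. Take $\rho$ with $Q'\subset B(q,\rho-3)$, and embed the balls of radius $\rho$ in a space $Z$ as in the definition. We work within distance $1$ of $Q'$, hence away from $\partial B(p_i,\rho)$ for large $i$. The currents $T_i$ of the balls converge weakly to $T$. Their mass measures $\mu_i$ and $\mu$ satisfy
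\begin{equation}\label{eq:closed}
\limsup_{i\to\infty}\mu_i(K)\le\mu(K)\qquad\text{for closed }K\subset Z,
\end{equation}
because mass is lower semicontinuous on open sets \cite{AK} and the total masses converge.

\emph{The region $\Omega_i$.} Let $d_S=\dist_Z(\cdot,S)$. As $s\to0$, we have $\mu(\{0<d_S\le s\})=s|\partial S|+o(s)$. Fix a small $s$. By \eqref{eq:closed} and the co-area formula, for large $i$ there is $s_i\in(s^2,s)$ such that $\Omega_i=W_i\cup(M_i\cap\{d_S<s_i\})$ satisfies (i).

\emph{A map to the end.} Let $\mathsf h$ be the positive square root of the matrix $(h_{jk})$, and let $\epsilon'>0$ be small. Cover $Q'$ by finitely many small balls $B_j\subset Z$ with centers $z_j\in Q'$, so that the components of $\mathsf h(z_j)x$ are $(1+\epsilon')$-Lipschitz on $B_j\cap N$. Extend each component to $Z$ with the same Lipschitz constant. Multiplying by $\mathsf h(z_j)^{-1}$ gives maps $F_j:Z\to\R^n$. Let $F=\sum\chi_jF_j$, where the $\chi_j$ form a Lipschitz partition of unity near $Q'$ and are supported in slightly smaller balls. Then $F=x$ on a neighborhood of $Q'$ in $N$.

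Let $d_Q=\dist_Z(\cdot,Q')$. On $M_i\cap\{d_Q<2t\}$,
\[dF=\sum\chi_j\,dF_j+\sum(F_j-F)\,d\chi_j,\]
and the second sum is $O(t)$, uniformly in $i$. If the balls and then $t$ are small, each component of $\mathsf h(F)\,dF$ therefore has norm at most $1+2\epsilon'$. By Hadamard's inequality, for small $\epsilon'$ the map $F$ from this set to the end of $N$ multiplies volumes by at most $1+\epsilon$. It multiplies areas by at most $\Lambda$. We also take $t$ so small that $F=x$ on $N\cap\{d_Q\le t\}$, and that $d_Q(z)<t$ and $F(z)\in S$ imply $d_S(z)<s^2$.

\emph{The map $Y$.} The closed set $K=\{t/2\le d_Q\le t\}\cap F^{-1}(\ol Q)$ misses $N$, so $\mu_i(K)\to0$ by \eqref{eq:closed}. By the co-area formula, for large $i$ there is $t_i\in(t/2,t)$ such that $U_i=M_i\cap\{d_Q<t_i\}$ has finite perimeter and $M_i\cap K\cap\{d_Q=t_i\}$ has area at most $1$. For a region $E$, the push-forward by $F$ of the oriented set $U_i\smallsetminus E$ is given by an integer-valued function $e_E$, its degree. Push-forward commutes with boundary, so the total variation of $e_E$ in $Q$ is at most $\Lambda(P(E)+1)$. Put
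\[Y(E)=Q\cap\{e_E\ne0\}.\]
Its characteristic function on $Q$ is $\min(|e_E|,1)$, which gives (iii). The area formula gives (ii). It also gives (v), since $U_i\cap F^{-1}(S)\subset\Omega_i$.

For (iv), let $\chi$ be a Lipschitz cutoff equal to $1$ on $\{d_Q\le t/2\}$ and to $0$ on $\{d_Q\ge t\}$. For $\varphi\in C_c^\infty(Q)$, since $\mu_i(K)\to0$,
\[\int\varphi\,e_{W_i}\,dx=T_i\big(\chi\,(\varphi\circ F),F^1,\dots,F^n\big)+o(1)\longrightarrow\pm\int\varphi\,dx,\]
with the sign fixed by the orientation of the end. The total variations are bounded, so $e_{W_i}\to\pm1$ in $L^1(Q)$. Hence $|Y(W_i)|\to|Q|>v$.
\end{proof}

\section{Proof of Theorem \ref{thm:example}}

We shorten distances along a dense network of thin tubes. Such tubes were introduced by Lee, Naber and Neumayer \cite{LNN} for $n\ge4$, and by Kazaras and Xu \cite{KX1} for $n=3$. Networks of them were used to produce conformal limits in \cite{LT,KX2}. We give an explicit version, since we must also exclude minimal hypersurfaces.

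Let $h=e^{-2\chi}|dx|^2$ be a smooth, rotationally symmetric metric on $\R^n$ that is a constant multiple of a Schwarzschild metric of positive mass outside a ball. After scaling, we may assume that the bounded function $\chi$ is nonnegative.

\begin{lemma}\label{lem:tubes}
Take finitely many disjoint closed line segments in $\R^n$. On each, let $\chi_0$ be a smooth function with $0\le\chi_0\le\chi$ that vanishes near the endpoints. Then there are admissible metrics $g_\ell$ on $\R^n$ such that, as $\ell\to\infty$,
\[\madm(g_\ell)\to0,\qquad(1-o(1))h\le g_\ell\le2e^{2\sup\chi}|dx|^2,\]
and the length element along the segments tends uniformly to $e^{-\chi_0}|dx|$.
\end{lemma}

\begin{proof}
Surround the segments by disjoint open cylinders of radius $\rho<1/e$. In each, use Euclidean coordinates $(y,t)\in\R^{n-1}\times\R$ with the segment on the $t$-axis, and let $r=|y|$. Let $\xi=\xi_1(t)\xi_2(r)$ be a cutoff equal to $1$ near the segment, and let $\tilde\xi$ be a cutoff equal to $1$ near $\spt\xi$. Both have compact support in the cylinder. Constants $C$ below are independent of $\ell$.

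Fix a smooth function $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. With $\bar r=\max(r,\exp(-e^{3\ell}))$, define
\[U(r)=\zeta\Big(\frac{\log\log(1/r)}\ell\Big),\qquad\Psi(r)=\frac1{\ell\,\bar r\log(1/\bar r)},\qquad\psi(r)=\int_0^r\Psi.\]
Then $\Psi$ is nonincreasing, $\psi\le4$, and $\psi\ge1$ on $\spt U'$. For a constant $\Gamma$ to be chosen, let $K_0(r)$ solve $-\Delta_yK_0=2\Gamma^2(U'^2+U)$ on $\{r<\rho\}$ with $K_0(\rho)=0$, and put $K=\Gamma^{-1}\log(1+K_0)$. Since $|K_0'|\le\frac Cr\int_0^r(U'^2+U)s\,ds$, for large $\ell$ we have
\begin{equation}\label{eq:small}
|K'|+U\le\frac C\ell\Psi,\qquad0\le K\le\frac C\ell,\qquad|U'|\le\frac C\ell\frac\psi r.
\end{equation}
Also $K_0\le1$ for large $\ell$, so $-\Delta_yK\ge\Gamma(U'^2+U+K'^2)$. Define
\[g'=e^{2a}|dy|^2+e^{2b}dt^2,\qquad b=-\chi_0(t)U,\qquad(n-2)a+b=k:=\xi K,\]
and let $g'$ be Euclidean outside the cylinders.

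\emph{Scalar curvature.} A direct computation gives
\[R_{g'}=-2e^{-2a}\Delta_yk+O\big(|\nabla_ya|^2+|\nabla_yb|^2+|a_{tt}|+a_t^2+b_t^2\big).\]
So we can fix $\Gamma$ such that $R_{g'}\ge\xi(U+K'^2)-C/\ell$ for large $\ell$. Let $v>0$ be a smooth radial superharmonic function on Euclidean space, with $\Delta v=-1$ on the cylinders, that is a multiple of $|x|^{2-n}$ near infinity. Put $\delta=\ell^{-1/2}$ and
\[g_\ell=(1+\delta v)^{\frac4{n-2}}g'.\]
On the cylinders, $\Delta_{g'}v=-1+O(\xi U+\xi|K'|+1/\ell)$. Using $C\delta|K'|\le K'^2+C^2\delta^2$, we find there
\[(1+\delta v)R_{g'}-\tfrac{4(n-1)}{n-2}\delta\Delta_{g'}v\ge\delta-C/\ell>0\]
for large $\ell$. Thus $g_\ell$ has nonnegative scalar curvature everywhere. Its mass is $O(\delta)$. The stated metric bounds and the convergence of the length element follow from the formulas, since $a\ge0$, $K\to0$, and $\spt U$ shrinks to the axis.

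\emph{Minimal hypersurfaces.} Let $X$ be the position vector field $x$ plus the sum, over the cylinders, of the $C^1$ fields $\delta\tilde\xi\psi\,\partial_r$. Let $\nu$ be any $g'$-unit vector, with orthonormal components $\nu_r$ and $\nu_t$ in the $r$ and $t$ directions. Near $\spt\xi$, the $g'$-divergence of $X$ along $\nu^\perp$ equals
\[n-1+\delta\Big[\Psi(1-\nu_r^2)+\frac\psi r(n-3+\nu_r^2+\nu_t^2)\Big]+X(k)+\nu_t^2X(a-b).\]
Since $\psi/r\ge\Psi$, the bracket is at least $\Psi+\nu_t^2\psi/r$. By \eqref{eq:small}, the last two terms are bounded in absolute value by $\frac C\ell(1+\Psi+\nu_t^2\psi/r)$. So the divergence is at least $n-1-o(1)$. Away from $\spt\xi$ the metric is Euclidean, and the divergence is at least $n-1-C\delta$. Passing to $g_\ell$ adds a constant multiple of $X(\log(1+\delta v))$, which is $O(\delta)$ uniformly on $\R^n$. Hence, for large $\ell$, every compact hypersurface has positive first variation along $X$, and $g_\ell$ is admissible.
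\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
For each $i$, choose a finite $1/i$-dense subset of $\{|x|\le i\}$. Join each pair of its points by a polygonal path whose $h$-length is within $1/i$ of their $h$-distance. Since $n\ge3$, we can make all the edges disjoint by shortening and moving them by arbitrarily small amounts. Apply Lemma \ref{lem:tubes} with $\chi_0=\chi$ except very near the endpoints, and with $\ell$ large. This gives admissible metrics $g_i$, uniformly equivalent to the Euclidean metric, with $\madm(g_i)\to0$. Their distance functions converge locally uniformly to $d_h$: the lower bound comes from $g_i\ge(1-o(1))h$, and the upper bound from following the segments.

We deduce intrinsic flat convergence as in the appendix of \cite{HLS}. For almost every $\rho$, all the balls $B_i=B_{g_i}(0,\rho)$ have finite perimeter. The ball $B=B_h(0,\rho)$ is round, and $|B_i\triangle B|\to0$. Let $K$ be a closed Euclidean ball containing all of these. The maps $\iota_i(x)=d_{g_i}(x,\cdot)$ embed $(K,d_{g_i})$ isometrically in $C(K)$. They are uniformly Lipschitz and converge uniformly to the corresponding embedding $\iota$ of $(K,d_h)$. The straight-line homotopy shows that $\iota_{i\#}[B]\to\iota_\#[B]$ in the flat norm, and the mass of $\iota_{i\#}([B_i]-[B])$ tends to zero. Thus $(\R^n,g_i,0)$ converges to $(\R^n,h,0)$ in the pointed intrinsic flat sense, while $\madm(h)>0$.
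\end{proof}

\end{document}
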